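# The complexity of nonnegative matrix factorization with sufficiently scattered data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sufficiently scattered condition (SSC) is the standard assumption under which a nonnegative or simplex-structured factorization $X=WH$ of rank $r$ is identifiable. We study whether it also makes the factors computable. On the usual scale of $p$-SSC conditions, $p=1$ is separability and the SSC is $p<\sqrt{r-1}$. We give a noise-robust polynomial-time algorithm for $p$ up to $(1-o(1))\sqrt r$. If the components are balanced, exact recovery extends to $p\le\sqrt r-O(\sqrt{\log n})$, where $n$ is the number of data points. Conversely, recovery under the SSC alone is NP-hard under randomized reductions. Under the randomized exponential time hypothesis, it remains intractable for $p^2=r-r^{\Omega(1)}$. Our main tool is an $O((d\log n)^{1/4})$-approximation for maximizing the Euclidean norm over a polytope with $n$ facets in $\mathbb R^d$.

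## 1. Introduction

Let $X=WH$, where $W$ has $r$ linearly independent columns and $H\in\mathbb R_+^{r\times n}$. Write $e$ for the all-ones vector, $e_i$ for the unit vectors, $\|\cdot\|$ for the Euclidean norm, and $\circ$ for the entrywise product.

The matrix $H$ satisfies the **SSC** if every $y$ with $H^\top y\ge0$ has $e^\top y\ge\|y\|$, with equality only for multiples of unit vectors. It satisfies the **$p$-SSC** if
$$\{x\ge0: e^\top x\ge p\|x\|\}\subseteq\operatorname{cone}(H).$$
The case $p=1$ is *separability*: the columns of $W$ occur, up to scaling, among the data. For $r>2$, the SSC holds exactly when the $p$-SSC holds for some $p<\sqrt{r-1}$ [BGS].

Put $q=\sqrt{r-p^2}$. The cone $\{e^\top x\ge p\|x\|\}$ is generated by the ball of radius $q$ around $e$. Hence the $p$-SSC says that
$$x\ge0,\quad \|x-e\|\le q\quad\Longrightarrow\quad x\in\operatorname{cone}(H).\tag{S}$$
We then say that $H$ has **margin $q$**. The SSC means some margin greater than $1$, and separability means margin $\sqrt{r-1}$.

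### Previous results

Nonnegative matrix factorization (NMF) is NP-hard in general [Va] and polynomial-time solvable under separability [AGKM]. Under the SSC [HSS], the true factorization is the unique one of minimum volume. This holds when the columns of $H$ sum to one [FMHS, LMLCA] and when its rows do [FHS].

These identifiability theorems have not come with polynomial-time algorithms.

- The inscribed-ellipsoid method [LWMCW] is correct under the SSC, but it enumerates all facets of the convex hull of the data.
- Abdolali, Barbarino and Gillis [ABG] characterize the factorization by maximizing the volume of a polar simplex and minimizing over the unknown center. The inner problem is nonconvex.
- Barbarino, Gillis and Saha [BGS] prove robustness under the $p$-SSC, with error of order $\sqrt\varepsilon$ for general $p$ at noise level $\varepsilon$. Their result concerns the global optimum of a nonconvex problem.

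Efficient algorithms beyond near-separability use other hypotheses, such as filled faces and general position [GZ], or a generative model [AGR, SWW]. Checking the SSC is NP-hard [HSS], but this says nothing about recovery when the SSC is promised. To my knowledge, the complexity of that recovery problem has remained open. See [FHSM] and [Gi, Chapter 4] for background.

### New results

Inputs are rational, and running time is measured in the input length. Randomized algorithms succeed with probability at least $2/3$.

**Theorem 1 (exact recovery).** There is an absolute constant $C$ with the following property. Suppose $X=WH$, $\operatorname{rank}W=r$, and $H\ge0$ has margin $q$.

**(a)** If the columns of $H$ sum to one and
$$q\ge C\min\{(r^6\log n)^{1/13},\ r^{9/19}\},$$
then $W$ and $H$ can be computed from $X$, up to permutation, in randomized polynomial time.

**(b)** Suppose instead that $H$ is *balanced*: some positive multiple of its vector of row sums is within distance $q/4$ of $e$. If
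$$q\ge C\min\{(r\log n)^{1/4},\ r^{1/3}\},$$
then the same conclusion holds, up to permutation and scaling.

Part (a) is the model of [ABG, BGS]. It covers all $p\le(1-O(r^{-1/19}))\sqrt r$. Part (b) includes the normalization of [FHS] and covers all $p\le\sqrt r-C^2\sqrt{\log n}$. Neither part assumes randomness or general position.

**Theorem 2 (noise).** For a large enough absolute constant $C$, let $H$ be as in Theorem 1(a). Let $W\in\mathbb R^{(r-1)\times r}$ have affinely independent columns, as in the dimension-reduced setting of [ABG]. Put $\sigma=\min\{\|Wu\|:e^\top u=0,\ \|u\|=1\}$. Perturb each column of $WH$ arbitrarily by at most $\varepsilon\sigma$, where $\varepsilon\le r^{-C}$. From the perturbed data one can compute, in randomized polynomial time, a matrix $\widehat W$ such that
$$\|\widehat W-W\Pi\|\le r^{O(1)}\varepsilon\|W\|$$
for some permutation matrix $\Pi$.

**Theorem 3 (hardness).** Consider recovering $W$ from $X=WH$, under the promise that $W\ge0$ is invertible and $H$ is column stochastic with equal row sums.

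**(a)** Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm succeeds on all instances satisfying the SSC. This holds even with $n=r^{O(1)}$.

**(b)** There is an absolute constant $c>0$ such that no randomized polynomial-time algorithm succeeds on all instances with margin $r^c$, unless 3-SAT on $N$ variables has a randomized $2^{o(N)}$-time algorithm.

In particular, minimum-volume NMF is hard under the SSC. So is the dual problem of [ABG], even when the correct center is given. Under the hypothesis in (b), Theorems 1 and 3 show that the margin needed for tractability lies between two fixed powers of $r$, both below the separable value $\sqrt{r-1}$.

**Theorem 4 (norm maximization).** The maximum Euclidean norm over a polytope in $\mathbb R^d$ given by $n$ inequalities can be approximated within a factor $O((d\log n)^{1/4})$ in randomized polynomial time.

The best previous general ratio I know, for polynomially many inequalities, is $O(\sqrt{d/\log d})$. That ratio is optimal for bodies given by an oracle [BGKKLS]. Much better ratios are known for centrally symmetric polytopes [NRT], but our polytopes are not symmetric.

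**Outline.** The true facets are vertices of the polar of the data. Section 2 finds moderately long vectors in this polar, and Section 3 uses them to construct a metric. Section 4 shows that, if the center is roughly right, the margin turns this approximation into exact recovery. A similar principle appears for stable cut problems in [MMV]. Section 5 finds the center, and Section 6 proves hardness.

## 2. Long vectors in polytopes

Define
$$\kappa(\gamma)=\min\{\sqrt{\gamma\log n},\ 1+\gamma/\log n\}.$$
Comparing $\log n$ with $\gamma^{1/3}$ gives $\kappa(\gamma)\le1+\gamma^{2/3}$.

**Lemma 5.** Let $K$ be a nonempty polytope given by $n\ge2$ inequalities in an affine subspace of a Euclidean space with norm $|\cdot|$. Let $A$ be a linear map from that Euclidean space to $\mathbb R^k$, with operator norm at most $1$ and squared Hilbert–Schmidt norm at most $\gamma$. In randomized polynomial time, with exponentially small failure probability, one can find $y_0\in K$ with
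$$\max_{y\in K}\|Ay\|^2\le O(\kappa(\gamma))\,|y_0|^2.$$

Theorem 4 is the case $A=I$.

*Proof.* Put $R=\max_K\|Ay\|$ and assume $R>0$. We solve polynomially many linear programs over $K$ and return the longest solution. Let $\rho$ be its length.

For uniform $\sigma\in\{\pm1\}^k$, put
$$f(\sigma)=\max_{y\in K}|\sigma^\top Ay|,\qquad w^2=\mathbb E f^2.$$
Then $R\le w$ and $f^2\le kR^2\le kw^2$.

*Step 1: random objectives.* The variable $f(\sigma)^2-w^2|A^*\sigma|^2/(2\gamma)$ has mean at least $w^2/2$ and is at most $kw^2$. It is therefore positive with probability at least $1/(2k)$. Maximize $\pm\sigma^\top Ay$ for polynomially many samples $\sigma$. Each sample satisfies $f(\sigma)\le|A^*\sigma|\rho$, so with the required probability
$$w\le\sqrt{2\gamma}\,\rho.\tag{1}$$

*Step 2: a representation by slacks.* Write the inequalities as $s_j(y)\ge0$, with $s_j$ affine, and put $s_0=1$. Consider families $v_0,\dots,v_n\in\mathbb R^k$ for which
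$$Ay=\sum_j s_j(y)v_j\tag{2}$$
identically on the affine subspace. Define
$$\mathcal N(v)=\max_{y\in K}\sum_j s_j(y)\|v_j\|.$$
We claim that some such family has $\mathcal N(v)=O(w\sqrt{\log n})$.

By Farkas' lemma, there are $\beta_j(\sigma)\ge0$ with
$$f(\sigma)-\sigma^\top Ay=\sum_j\beta_j(\sigma)s_j(y).$$
Multiply by $-\sigma$ and take expectations. Since $f$ is even, this gives (2) with $v_j=-\mathbb E[\beta_j(\sigma)\sigma]$. Let $u_j$ be a unit vector with $u_j^\top v_j=\|v_j\|$. For $y\in K$,
$$\sum_js_j(y)\|v_j\|
=\mathbb E\sum_j\beta_j(\sigma)s_j(y)(-\sigma^\top u_j)
\le\mathbb E\Big[2f(\sigma)\max_j|\sigma^\top u_j|\Big].$$
The subgaussian bound $\mathbb E\max_j(\sigma^\top u_j)^2=O(\log n)$ and Cauchy–Schwarz prove the claim.

*Step 3: objectives from the representation.* Condition (2) is a linear system in $v$. The function $\mathcal N$ is convex and can be evaluated by linear programming. Choosing basic Farkas multipliers shows that the family above has norm at most exponential in a polynomial of the input length. Thus the ellipsoid method [GLS] finds a family satisfying (2) with $\mathcal N(v)=O(w\sqrt{\log n})$.

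For each $j$, maximize $v_j^\top Ay$ over $K$. The maximum is at most $\|v_j\|\rho$. If $y$ attains $R$, then
$$R^2=\sum_js_j(y)\,v_j^\top Ay\le\mathcal N(v)\rho=O(\sqrt{\gamma\log n})\rho^2,$$
where the last step uses (1).

*Step 4: the second bound.* We use the block method of [BGKKLS]. Sort an eigenbasis of $A^*A$ by decreasing eigenvalue and divide it into blocks of size $b=\lceil\log n\rceil$. In the span of each block, maximize over $K$ along every direction in a $1/2$-net of the unit sphere. Each net has $2^{O(b)}=n^{O(1)}$ elements.

Every $y\in K$ then has projection of length at most $2\rho$ on each block. The largest eigenvalues of the blocks sum to at most $1+\gamma/b$. Hence $R^2\le4(1+\gamma/b)\rho^2$. ∎

Square roots and eigenvectors are needed only for this lemma and its inputs. Rational approximations suffice, because the conclusion allows constant-factor losses.

## 3. Constructing a metric

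### Conventions

After discarding dependent rows of $X$, we may assume that $W$ is invertible. Our constructions are invariant under a linear change of coordinates, with points transformed by $W$ and linear functionals by $W^{-\top}$. We therefore analyze them in coordinates where $X=H$. The algorithm does not know these coordinates. In particular, it does not know the point $e$ or the norm $\|\cdot\|$.

Since $q<\sqrt r$, choosing $C$ large lets us assume that $q$ and $r$ exceed any fixed constant. Set
$$\eta=r^{-5},\qquad\delta=r^{-8},\qquad\mathcal C=\{y:H^\top y\ge0\}.$$
To treat noise at the same time, we assume only that $H\ge0$ and
$$x\ge\varepsilon e,\quad\|x-e\|\le q\quad\Longrightarrow\quad x\in\operatorname{cone}(H).\tag{S$_\varepsilon$}$$
Here $\varepsilon\ge0$ is at most a sufficiently small inverse power of $r$. We write $O^*(\varepsilon)$ for a quantity bounded by $r^{O(1)}\varepsilon$.

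Applying (S$_\varepsilon$) to $x=e-(1-\varepsilon)f$ gives
$$f\le e,\quad\|f\|\le q,\quad y\in\mathcal C\quad\Longrightarrow\quad(1-\varepsilon)f^\top y\le e^\top y.\tag{3}$$

### Stable designs

Fix a point $c$ in the interior of $\operatorname{cone}(H)$. The polar polytope
$$K=\{y\in\mathcal C:c^\top y=1\}$$
contains the points $a_i=e_i/c_i$, which represent the true facets. Let $Z$ be either empty or a second explicitly given polytope.

A **design** is a finite family of *atoms* $v$, each assigned to $K$ or to $Z$, with positive weights $\lambda_v$ summing to $r$. We require $M=\sum_v\lambda_vvv^\top$ to be invertible. Define
$$\langle y,y'\rangle=y^\top M^{-1}y',\qquad |y|^2=\langle y,y\rangle.$$
Then
$$\sum_v\lambda_v\langle v,y\rangle^2=|y|^2,\qquad\sum_v\lambda_v|v|^2=r.\tag{4}$$

**Lemma 6.** There is an absolute constant $C_0$ such that a design with the following properties can be computed in randomized polynomial time, with exponentially small failure probability.

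- **(D1)** $|\langle v,y\rangle|\le1+\delta$ for every atom $v$ and every $y\in K\cup Z$.
- **(D2)** If $v$ is an atom, $y\in K$, and $\langle v,y\rangle\ge1-\eta$, then $|y-v|^2\le8r\eta$.
- **(D3)** Let $B$ be the set of all atoms, or the set of atoms assigned to $Z$, and let $\lambda(B)$ be its weight. For every $y\in K$,
$$\sum_{v\in B}\lambda_v\langle v,y\rangle^2\le C_0\,\kappa(\lambda(B)).$$

We call such a design *stable*.

*Proof.* We use the classical determinant-increasing iteration for optimal designs, as in [Kh]. Start with $r$ linearly independent vertices of $K$, each of weight one.

Call $y$ *long* if $|y|^2>1+\delta$. A long point of $K$ or $Z$ yields a long vertex of the same polytope, by maximizing $\langle y,\cdot\rangle$. Given a long vertex $y$, put $t=\delta/6$, multiply all weights by $1-t/r$, and add $y$ with weight $t$. This increases $\log\det M$ by at least
$$r\log(1-t/r)+\log(1+t(1+\delta))\ge t\delta-3t^2=\delta^2/12.$$
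Vertices have polynomial bit length. So there are only polynomially many updates, and all numbers retain polynomial bit length.

In each round, search for a long point as follows.

1. For each atom $v$, maximize $\pm\langle v,\cdot\rangle$ over $K$ and over $Z$.
2. For each pair of atoms $v,v'$, maximize $\pm\langle v',\cdot\rangle$ over the cap $\{y\in K:\langle v,y\rangle\ge1-\eta\}$, if it is nonempty.
3. For both choices of $B$, apply Lemma 5 to $K$ and the map $Ay=(\sqrt{\lambda_v}\langle v,y\rangle)_{v\in B}$.

Stop when none of the resulting points is long. Then no atom is long, and test 1 gives (D1) by Cauchy–Schwarz.

Each optimizer $y'$ in test 2 satisfies $|y'-v|^2\le2\delta+2\eta\le4\eta$. Thus $\langle v',y-v\rangle^2\le8\eta$ for every $y$ in the cap and every atom $v'$. Summing by (4) gives (D2).

By (4), the map in test 3 has operator norm at most $1$. Its squared Hilbert–Schmidt norm is at most $2\lambda(B)$. Lemma 5 gives (D3). ∎

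## 4. Recovering the facets from an approximate center

The procedure **Facets$(c)$** has three steps.

1. Compute a stable design with $Z=\varnothing$.
2. Discard the *short* atoms, those with $|v|^2<1-\eta/2$. Among the rest, choose a maximal set with pairwise $|\cdot|$-distances at least $1$.
3. For each chosen atom $v$, output a maximizer of $\langle v,\cdot\rangle$ over $K$.

**Proposition 7.** Suppose that
$$\|c-e\|\le q/4,\qquad \varepsilon':=\varepsilon/\min_ic_i\le\eta/4,\qquad q^2\ge64(C_0\kappa(r)+2).$$
Then Facets$(c)$ outputs exactly $r$ vectors. After reordering, they satisfy
$$\|c\circ y_i-e_i\|\le4\sqrt r\,\varepsilon'.$$

*Proof.* Write $\hat y=c\circ y$. Then $y=\sum_i\hat y_ia_i$, and $e^\top\hat y=1$ on $K$. We first note that
$$-2e\le f\le(1-\varepsilon')e,\quad\|f\|\le q/4\quad\Longrightarrow\quad f^\top\hat y\le1\ \text{ for all }y\in K.\tag{5}$$
Indeed, $x=c-c\circ f$ satisfies $x\ge\varepsilon e$ and
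$$\|x-e\|\le\|c-e\|+\|f\|+2\|c-e\|\le q.$$
So $x\in\operatorname{cone}(H)$, which gives (5).

For an atom $v$, let $f_v=(\langle v,a_i\rangle)_i$, so that $\langle v,y\rangle=f_v^\top\hat y$. By (D1), $\|f_v\|_\infty\le1+\delta$. Call $v$ *heavy* if $\|f_v\|>q/8$, and let $h$ be the total weight of the heavy atoms. Call $v$ *good* if it is neither heavy nor short.

The sum $\sum_v\lambda_v(1+\delta-|v|^2)=\delta r$ has nonnegative terms. Hence the short atoms have total weight at most $2\delta r/\eta=2r^{-2}$.

*Each good atom is close to a true facet.* Suppose all entries of $f_v$ were less than $1-\eta$. Then (5) would apply to $f_v/(1-3\eta/4)$ and give $|v|^2\le1-3\eta/4$, making $v$ short. Thus $\langle v,a_i\rangle\ge1-\eta$ for some $i$. Fix such an $i$ and call it the *type* of $v$. By (D2),
$$|v-a_i|^2\le8r^{-4}.\tag{6}$$

*Every type occurs.* Let $s$ be the number of missing types. Let $Q$ be the orthogonal projection, for $\langle\cdot,\cdot\rangle$, onto the orthogonal complement of those $a_i$ whose types occur. It has rank $s$. By (4) and (6),
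$$s=\sum_v\lambda_v|Qv|^2\le8r^{-3}+(1+\delta)(h+2r^{-2})\le h+O(r^{-2}).\tag{7}$$

Now use (6) for the types that occur and (D3) for the others:
$$\sum_v\lambda_v\|f_v\|^2=\sum_i|a_i|^2\le r+O(r^{-1})+sC_0\kappa(r).\tag{8}$$
The left side is at least
$$(r-h-2r^{-2})(1-\eta)^2+hq^2/64.$$
Together with (7), this yields
$$h\big(q^2/64-1-C_0\kappa(r)\big)=O(r^{-1}).$$
Hence $h=O(r^{-1})$. Since $s$ is an integer, (7) gives $s=0$.

*The metric is nearly correct.* Let $F$ have rows $\sqrt{\lambda_v}f_v^\top$. Form $F_0$ by keeping the type entry of each good row and setting every other entry to zero. By (8), $\|F\|_F^2\le r+O(r^{-1})$, while $\|F_0\|_F^2\ge r-O(r^{-1})$. Thus $\|F-F_0\|_F^2=O(r^{-1})$.

The columns of $F_0$ have disjoint supports, and those of $F$ have norms $|a_i|=1+O(r^{-2})$. So the Gram matrix $G=(\langle a_i,a_j\rangle)=F^\top F$ satisfies
$$\|G-I\|=O(r^{-1/2}).$$
Since $f_v=G\hat v$ and $|v|^2=\hat v^\top G\hat v$, every atom has $\|f_v\|\le2$. Thus no atom is heavy, and every non-short atom is good.

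By (6), good atoms of the same type are at distance $o(1)$, and those of different types are at distance $\sqrt2+o(1)$. Step 2 therefore chooses one atom of each type. An atom of type $i$ also satisfies $\|f_v-e_i\|=o(1)$.

*The final linear programs.* Let $v$ have type $i$, let $y$ be its output, and put $f=f_v/(f_v)_i$. Since $a_i\in K$, optimality gives $f^\top\hat y\ge1$.

For any $u$ with $u_i=0$ and $\|u\|\le1/2$, implication (5) applies to $(1-\varepsilon')(f+u)$. It gives $u^\top\hat y\le2\varepsilon'$. So the entries of $\hat y$ outside position $i$ have Euclidean norm at most $4\varepsilon'$. The identity $e^\top\hat y=1$ completes the proof. ∎

**Proof of Theorem 1(b).** Let $c$ be the sum of the data columns. It lies in the interior of their cone, and rescaling it merely rescales $K$. Proposition 7 with $\varepsilon=0$ returns positive multiples of the $e_i$. Evaluating these functionals on the data gives the rows of $H$ up to scaling, and linear algebra then gives $W$. ∎

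## 5. Finding the center

Assume now that $H$ is column stochastic and that $q$ is as in Theorem 1(a). This implies the lower bound on $q$ in Proposition 7.

The *functional* $x\mapsto e^\top x$ is known, because it equals one on all data points. The *point* $e$ is still unknown. In [ABG] it is characterized as the minimizer of a convex function, but evaluating that function requires global volume maximization. We instead construct a separating hyperplane directly.

**Proposition 8.** Given $c$ in the interior of $\operatorname{cone}(H)$ with $e^\top c=r$, one can compute in randomized polynomial time a vector $\xi\in\mathcal C$ such that $c^\top\xi\le r$ and
$$\|c-e\|>q/4\quad\Longrightarrow\quad e^\top\xi\ge c^\top\xi+1.$$

*Proof.* Put
$$\zeta=3/q^2,\qquad Z=\{z:\|H^\top z\|_\infty\le\zeta\}.$$
Since $H$ is column stochastic, $Z$ contains $[-\zeta,\zeta]^r$.

For $z\in Z$ and $x\in\operatorname{cone}(H)$, we have $|x^\top z|\le\zeta e^\top x$. If the positive part $z_+$ is nonzero, apply this to $x=e$ and to $x=e+qz_+/\|z_+\|$. The latter has coordinate sum at most $2r$, so $q\|z_+\|\le3r\zeta$. The same holds for $-z$. Therefore
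$$\|z\|\le13r/q^3\qquad(z\in Z).\tag{9}$$

Compute a stable design for $K$ and $Z$. Let $\gamma$ be the weight of its $Z$-atoms, and put
$$\xi=\sum_{K\text{-atoms }v}\lambda_vv.$$
Then $\xi\in\mathcal C$ and $c^\top\xi=r-\gamma$.

For the analysis, define $\phi_i=\min\{1/c_i,3\}$ and
$$x_v=\frac{\phi\circ M^{-1}v}{1+\delta}.$$
We have $|(x_v)_i|\le|\langle v,a_i\rangle|/(1+\delta)\le1$. Applying (D1) on the cube inside $Z$ gives $\|x_v\|_1\le3/\zeta=q^2$. Thus $\|x_v\|\le q$, and (3) shows that
$$(1-\varepsilon)x_v^\top v\le e^\top v\qquad\text{for every $K$-atom }v.\tag{10}$$

Apply (D3) at each $a_i$ and sum over $i$. This gives
$$\sum_{Z\text{-atoms}}\lambda_v\|x_v\|^2\le rC_0\kappa(\gamma).$$
By (9) and Cauchy–Schwarz,
$$\sum_{Z\text{-atoms}}\lambda_vx_v^\top v\le\Theta\sqrt{\gamma\kappa(\gamma)},\qquad\Theta=13\sqrt{C_0}\,r^{3/2}/q^3.$$
The bound $\kappa(\gamma)\le\sqrt{\gamma\log n}$ makes the right side at most $\max\{\gamma,\Theta^4\log n\}$. The bound $\kappa(\gamma)\le2\max\{1,\gamma\}^{2/3}$ makes it at most $\max\{1,\gamma,8\Theta^6\}$. By hypothesis, either $q^{13}\ge C^{13}r^6\log n$ or $q^{19}\ge C^{19}r^9$. In either case,
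$$\sum_{Z\text{-atoms}}\lambda_vx_v^\top v\le\gamma+q/20.\tag{11}$$

Multiply $\sum_v\lambda_vM^{-1}vv^\top=I$ by $\operatorname{Diag}(\phi)$ and take traces. Using (10) and (11), we obtain
$$\frac{\sum_i\phi_i}{1+\delta}\le\frac{e^\top\xi}{1-\varepsilon}+\gamma+\frac q{20}.\tag{12}$$

Finally, let $u=c-e$. Checking the cases $c_i\ge1/3$ and $c_i<1/3$ gives
$$\phi_i+c_i-2\ge\frac{u_i^2}{1+|u_i|}.$$
Since $\sum_ic_i=r$, it follows that
$$\sum_i\phi_i\ge r+\frac{\|u\|^2}{1+\|u\|}\ge r+\|u\|-1.$$
If $\|u\|>q/4$, then (12) gives $e^\top\xi\ge r-\gamma+1$. ∎

### A polynomial list containing a good center

Compute $r$ data columns such that every data column is a linear combination of them with coefficients in $[-2,2]$. This is a barycentric spanner [AK]. It is found by exchanging columns whenever an exchange more than doubles the absolute determinant.

Let $\bar x$ be the sum of these columns. It is interior to $\operatorname{cone}(H)$ and satisfies $e^\top\bar x=r$. Moreover, $H_{ij}\le2\bar x_i$ for all $i,j$. Since $e/r$ is a convex combination of data columns, $\bar x_i\ge1/(2r)$.

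Let $P=\{x\in\operatorname{cone}(H):e^\top x=r\}$. Run the ellipsoid method in its affine hull, with the unknown target
$$T=\{x:e^\top x=r,\ \|x-e\|\le1/(8r)\}\subseteq P.$$
If a query $c_0$ lies outside $P$, separate it from $P$ by linear programming. Otherwise, record the point
$$c=(1-r^{-3})c_0+r^{-3}\bar x$$
and use the vector $\xi$ of Proposition 8 as the cut. Stop if $\xi$ is constant on the affine hull.

Suppose that $\|c-e\|>q/4$. For $x\in T$, condition (S$_\varepsilon$) puts $e+4r(x-e)$ in $\operatorname{cone}(H)$. Hence
$$x^\top\xi\ge\Big(1-\frac1{4r}\Big)e^\top\xi\ge c^\top\xi+\frac12>\frac{c^\top\xi}{1-r^{-3}}\ge c_0^\top\xi.$$
Thus every cut is valid for $T$ until a point with $\|c-e\|\le q/4$ has been recorded.

In the coordinates of the spanner, $P\subseteq[-2r,2r]^r$, and $T$ contains a relative ball of radius $1/(8r^{3/2})$. The usual volume argument therefore shows that such a point is recorded within polynomially many queries. Every recorded point has $\min_ic_i\ge r^{-4}/2$, so Proposition 7 applies to that point.

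### Selecting the answer

Run Facets$(c)$ for every recorded $c$. Keep an output if it consists of $r$ linearly independent vectors having the known functional $e$ as a positive combination. Rescale these vectors to form a matrix $Y$ with $Ye=e$.

Select the $Y$ with largest $|\det Y|$. By Proposition 7, one candidate equals $I+O^*(\varepsilon)$ up to permutation. So the selected matrix has $|\det Y|\ge1-O^*(\varepsilon)$.

**Lemma 9.** If $Y$ has columns in $\mathcal C$, $Ye=e$, and $|\det Y|\ge1-O^*(\varepsilon)$, then $Y$ is within $O^*(\varepsilon)$ of a permutation matrix.

*Proof.* The column sums $\mu_j$ are positive, since $e$ is interior to $\operatorname{cone}(H)$, and they total $r$. Divide each column by its sum to obtain $\bar Y$. The arithmetic–geometric mean inequality gives $|\det\bar Y|\ge|\det Y|$.

Let $y$ be a column of $\bar Y$. Taking $f=y/\|y\|$ in (3) gives $\|y\|\le1/(1-\varepsilon)$. Hadamard's inequality then forces $\|y\|\ge1-O^*(\varepsilon)$ for every column.

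The largest entry $y_i$ exceeds $\|y\|/2$, since otherwise $f=2y/\|y\|$ contradicts (3). Put $z=y-y_ie_i$. If $z\ne0$, taking $f=e_i+z/\|z\|$ in (3) gives
$$y_i+\|z\|\le1/(1-\varepsilon).$$
Square this and subtract $\|y\|^2$. We get $\|z\|=O^*(\varepsilon)$, and hence $y=e_i+O^*(\varepsilon)$.

The determinant bound forces different columns to have different indices $i$. Finally, $\mu=\bar Y^{-1}e=e+O^*(\varepsilon)$. ∎

**Proof of Theorem 1(a).** With $\varepsilon=0$, the selected $Y$ is a permutation matrix. Its columns, evaluated on the data, give the rows of $H$. There are polynomially many calls to Lemma 5, so a union bound controls the failure probability. ∎

**Proof of Theorem 2.** Append a row of ones to $W$ and to the data. The perturbed data are $W(H+E)$, where each column of $E$ has sum zero and norm at most $\varepsilon$. Put
$$S=\frac{I+\varepsilon ee^\top}{1+r\varepsilon},\qquad H'=S(H+E).$$
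Then $H'$ is nonnegative and column stochastic, and the data equal $(WS^{-1})H'$.

The set $\operatorname{conv}(H)$ contains a relative ball of radius $1/r$ around $e/r$. Comparing support functions shows that $\operatorname{conv}(H+E)$ contains $\operatorname{conv}(H)$ shrunk about $e/r$ by the factor $1-r\varepsilon$. Hence $\operatorname{conv}(H')$ contains it shrunk by $1-\tau$, where $\tau=2r\varepsilon$.

Suppose $x'\ge2\tau e$ and $\|x'-e\|\le q/2$. The mean entry $t$ of $x'$ lies in $[1/2,3/2]$. So the vector
$$x=te+\frac{x'-te}{1-\tau}$$
is nonnegative and within distance $q$ of $e$. Thus $x\in\operatorname{cone}(H)$, and therefore $x'\in\operatorname{cone}(H')$.

We have shown that $H'$ satisfies (S$_{4r\varepsilon}$) with $q/2$ in place of $q$. By Lemma 9, the algorithm returns the simplex with vertex matrix
$$WS^{-1}Y^{-\top}=W(\Pi+O^*(\varepsilon)).$$
Deleting the appended row proves the theorem. ∎

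## 6. Hardness

We hide a unique satisfying assignment in all $r$ vertices of a regular simplex.

**Lemma 10.** Let $V$ be a Euclidean space of dimension $r-1$. Let
$$K=\{z\in V:1+b_j(z)\ge0,\ j\le n\}$$
be bounded, where the $b_j$ are linear functionals. Suppose that $z_1,\dots,z_r\in K$ satisfy $z_i\cdot z_k=r\mathbf 1_{i=k}-1$. Let $X$ have columns $(1,b_j)$, let $W$ have columns $(1,\,z\mapsto z_i\cdot z)$, and put $H_{ij}=(1+b_j(z_i))/r$.

Then $X=WH$, $W$ is invertible, and $H$ is column stochastic. Moreover:

1. If $\|z\|^2\le r-1$ on $K$, with equality only at the $z_i$, then $H$ satisfies the SSC.
2. If every vertex of $K$ other than the $z_i$ has $1+\|z\|^2\le r/q^2$, then $H$ has margin $q$.
3. If a group of linear maps permutes the $b_j$ and acts transitively on the $z_i$, then $H$ has equal row sums.

*Proof.* The Gram matrix gives $\sum_iz_i=0$ and $\sum_i(z_i\cdot z)z_i=rz$ for all $z\in V$. The first assertions follow, and item 3 is immediate.

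The map $y\mapsto(e^\top y,\sum_iy_iz_i)$ identifies $\{y:H^\top y\ge0\}$ with the cone over $\{1\}\times K$. If $y$ corresponds to $(1,z)$, then $r\|y\|^2=1+\|z\|^2$. This proves item 1.

In item 2, each generator $y$ of that cone is a unit vector or satisfies $e^\top y\ge q\|y\|$. In both cases $x^\top y\ge0$ whenever $x\ge0$ and $\|x-e\|\le q$. Cone duality gives (S). ∎

In both constructions below, the entries of $W$ have a known bound. Adding a large multiple of the first row to the other rows, in both $X$ and $W$, makes them nonnegative. Recovering $W$ reveals the $z_i$.

We use the Valiant–Vazirani theorem [VV]. Given a satisfiable 3-CNF formula, it produces polynomially many 3-CNF formulas in randomized polynomial time. With probability at least $1/2$, one of them has exactly one satisfying assignment, and that assignment yields one for the original formula.

It therefore suffices to find the satisfying assignment when it is unique. On other formulas we impose a time limit and check any proposed answer. Formulas can be padded with variables fixed by unit clauses.

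### Proof of Theorem 3(a)

Let $r=2^k$, and index the coordinates of $V=\mathbb R^{r-1}$ by the nonempty sets $S\subseteq[k]$. For a sign vector $z$ and $|S|\ge2$, define
$$u_S=z_S\,z_{S\setminus\{\min S\}}\,z_{\{\min S\}}.$$
By induction on $|S|$, sign vectors $z$ correspond bijectively to choices of the singleton signs $z_{\{i\}}$ and the signs $u_S$. For $t\in\{\pm1\}^k$, the transformation
$$z_S\longmapsto z_S\prod_{i\in S}t_i\tag{13}$$
preserves every $u_S$.

Regard the $r-1-k$ signs $u_S$ as the variables of a uniquely satisfiable 3-CNF formula. A clause involves a set $T$ of between three and nine coordinates of $z$. For each pattern $s\in\{\pm1\}^T$ violating the clause, impose
$$\sum_{S\in T}s_Sz_S\le|T|-2.$$
Let $K$ be the subset of $[-1,1]^{r-1}$ satisfying these inequalities. All right-hand sides are positive, so the inequalities can be normalized as in Lemma 10.

The sign vectors in $K$ are exactly those encoding the satisfying assignment. They form one orbit of size $r$ under (13). Two distinct members, indexed by $t$ and $t'$, have inner product
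$$\prod_i(1+t_it'_i)-1=-1.$$
Every other point of $K$ has squared norm less than $r-1$. The transformations (13) permute the inequalities.

Lemma 10 now gives an SSC instance of polynomial size with equal row sums. Any column of $W$ reveals the satisfying assignment. ∎

### Proof of Theorem 3(b)

We must now make every unwanted vertex short. We use the following low-degree test [HKSS], which strengthens that of Arora and Sudan [AS].

> There is an absolute $\tau>0$ such that the following holds. Let $F:\mathbb F_\ell^m\to\mathbb F_\ell$, and assign to each line a polynomial of degree at most $D$. Suppose that, for a random line and a random point on it, this polynomial agrees with $F$ with probability at least $\beta$. If $\beta>\beta_0>(D/\ell)^\tau$, then $F$ agrees with a polynomial of total degree at most $D$ on at least a $\beta-\beta_0$ fraction of the points.

Fix an integer $a\ge4$ with $(a-1)\tau>1$. Let $m\ge3$ be a constant chosen at the end, let $D$ be large, and choose a prime $\ell\in[D^a,2D^a]$. Then line agreement $2/D$ implies global agreement $1/D$. Write $\mathbb F=\mathbb F_\ell$ and $r=\ell^{m+1}$. All polynomials below have total degree at most $D$.

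**Encoding.** For a polynomial $f$ on $\mathbb F^m$, let
$$f^\flat(x)=f(x)-f(0)-\nabla f(0)\cdot x.$$
The value $f^\flat(x)$ depends only on the restriction of $f$ to the span of $x$. The polynomials $f^\flat$ form a space of dimension
$$N=\binom{m+D}{m}-m-1\ge D^{m-1}.$$
By linear algebra, choose a set $I$ of $N$ points on which evaluation is a bijection from this space to $\mathbb F^I$. Identify $I$ with the variables of a uniquely satisfiable 3-CNF formula.

Call $f$ a *solution* if $f^\flat|_I$ is the satisfying $0/1$ assignment. There are exactly $r$ solutions, and they differ by affine functions.

A *solid* is a three-dimensional affine subspace $\Phi$. If $0\notin\Phi$, call every polynomial on $\Phi$ admissible. If $0\in\Phi$, call $g$ admissible when $g^\flat$ is Boolean on $I\cap\Phi$ and satisfies every clause whose variables lie in $\Phi$. Any three points lie in a solid through $0$. Hence $f$ is a solution exactly when all its restrictions to solids are admissible.

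**The polytope.** Introduce a *site* for each point $x\in\mathbb F^m$, at which $f$ takes the value $f(x)$. Also introduce a site for each line through $0$. Fix a nonzero representative $x$ of that line, and let $f$ take the value $\nabla f(0)\cdot x$ there.

There are $L=(r-1)/(\ell-1)$ sites. On the space of affine functions, they represent each nonzero linear functional exactly once up to scaling. The sites of a solid are its points and the lines through $0$ that it contains.

Consider families $\mu=(\mu_s)$ indexed by sites, where each $\mu_s\in\mathbb R^{\mathbb F}$ has sum one. With the uniform family as origin, they form a space $V$ of dimension $L(\ell-1)=r-1$. Give it the norm
$$\|\mu\|_V^2=\ell\sum_s\|\mu_s-e/\ell\|^2.$$
Let $K$ consist of those $\mu$ with the following property: for every solid $\Phi$, some probability distribution $\nu_\Phi$ on its admissible polynomials has marginal $\mu_s$ at every site $s$ of $\Phi$.

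A solution $f$ gives a family of point masses $\mu^f\in K$. If two solutions agree at $J$ sites, their inner product is $\ell J-L$. Distinct solutions differ by a nonzero affine function, so they agree at $(\ell^m-1)/(\ell-1)=(L-1)/\ell$ sites. Thus the $\mu^f$ have the Gram matrix required by Lemma 10.

The constraint for one solid is a polytope with at most $\ell^{\ell^3}$ vertices in dimension at most $2\ell^4$. Its facets can be enumerated in time $2^{O(\ell^8)}$. It contains the projection of the simplex spanned by the $\mu^f$, so the origin is in its interior.

There are at most $\ell^{4m}$ solids. We can therefore list normalized inequalities for $K$ in time $2^{O(\ell^8)}$. Adding affine functions permutes these inequalities and acts transitively on the solutions.

**Claim.** Every vertex $\mu$ of $K$ with $1+\|\mu\|_V^2>4r/D$ equals $\mu^f$ for a solution $f$.

There are at most $2\ell^{m-1}$ line sites, so
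$$1+\|\mu\|_V^2\le\ell\sum_s\|\mu_s\|^2\le r\big(\mathbb E_x\|\mu_x\|^2+2/\ell\big).$$
Hence $\mathbb E_x\|\mu_x\|^2\ge3/D$.

For each line $\Lambda$, choose a solid containing it and restrict that solid's distribution to obtain $\nu_\Lambda$. Independently sample $F(x)\sim\mu_x$ for every point and a polynomial from $\nu_\Lambda$ for every line. The expected line agreement is $\mathbb E_x\|\mu_x\|^2$. So with probability at least $1/D$, the line agreement is at least $2/D$. In that event, $F$ agrees with some polynomial on at least a $1/D$ fraction of the points.

For a polynomial $f$, put $w(f)=\mathbb E_x\mu_x(f(x))$. By Hoeffding's inequality, the probability that some $f$ has agreement with $F$ exceeding $w(f)+1/(2D)$ is at most
$$\ell^{(D+1)^m}\exp\big(-\ell^m/(2D^2)\big)<1/D.$$
Consequently some polynomial $f$ has $w(f)\ge1/(2D)$.

Distinct polynomials on a line or solid $\Psi$ agree on at most a $D/\ell$ fraction of its points. Therefore
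$$\nu_\Psi(f|_\Psi)\ge\mathbb E_{x\in\Psi}\mu_x(f(x))-D/\ell.\tag{14}$$
Fix any point $x_0$. Averaging over the lines through $x_0$ gives one on which the mean of $\mu_x(f(x))$ is at least $w(f)-1/\ell$. Applying (14) to this line gives
$$\mu_{x_0}(f(x_0))\ge w(f)-(D+1)/\ell.$$
Since $x_0$ was arbitrary, a second application of (14) gives
$$\nu_\Phi(f|_\Phi)\ge w(f)-(2D+1)/\ell>0$$
for every solid $\Phi$.

Thus every restriction of $f$ is admissible, and $f$ is a solution. Moreover, we can subtract a common small mass $t>0$ at $f|_\Phi$ from every $\nu_\Phi$ and renormalize. This writes $\mu=t\mu^f+(1-t)\mu'$ with $\mu'\in K$. Since $\mu$ is a vertex, $\mu=\mu^f$. The claim follows.

**Parameters.** By Lemma 10, the instance has margin $\sqrt D/2$. For large $D$, this is at least $r^c$ with $c=1/(3a(m+1))$.

Suppose the original formula has $N_0$ variables, and the Valiant–Vazirani formulas have at most $N_0^k$ variables, where $k$ is an absolute constant. Choose
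$$m=16ak+1,\qquad D=\lceil N_0^{1/(16a)}\rceil.$$
Then $N\ge N_0^k$ and $\ell^8=O(\sqrt{N_0})$. A polynomial-time recovery algorithm would therefore solve 3-SAT in randomized time $2^{O(\sqrt{N_0})}$. ∎

## 7. Scope

The hypotheses of Theorem 1 can hold with polynomially many data points, all of them highly mixed.

**Proposition 11.** Let $5\le q<\sqrt r$, and let $H$ have independent Bernoulli entries with mean $\theta=q^{-2}$. If $n\ge Crq^4\log q$ for a large enough absolute $C$, then $H$ has margin $q$ with probability at least $0.99$.

*Proof.* Suppose $x\ge0$, $\|x-e\|\le q$ and $x^\top y<0$. Round each $x_i<1/2$ to $0$ or $1/2$ without increasing $x^\top y$. Then $\|x-e\|\le2q$.

Let $h'$ have independent Bernoulli entries with means $\theta x_i\in\{0\}\cup[\theta/2,1/2]$. The variable $y^\top h'$ has negative mean, and its centered fourth moment is $O(1/\theta)$ times its squared variance. The fourth-moment inequality gives $\Pr(y^\top h'<0)=\Omega(\theta)$.

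The density of $h'$ with respect to a column $h$ of $H$ has second moment
$$\prod_i\Big(1+\frac{\theta(x_i-1)^2}{1-\theta}\Big)\le\exp(8).$$
By Cauchy–Schwarz, $\Pr(y^\top h<0)=\Omega(\theta^2)$. By the $\varepsilon$-net theorem for halfspaces [HW], with probability at least $0.99$ every halfspace of this mass contains a column of $H$. In that event no point $x$ as in (S) can be separated from $\operatorname{cone}(H)$. ∎

A column in this model mixes about $r/q^2$ components. At the threshold of Theorem 1(b), this is of order $\sqrt{r/\log r}$.

The results are asymptotic, and the polynomials in the running time and noise bounds are large. In Theorem 3(b), $n$ is superpolynomial in $r$, so that result should be compared with the bounds in Theorem 1 that do not involve $n$. The exact threshold exponent remains open. Under the randomized exponential time hypothesis, it lies in $[c,1/3]$ for balanced data and in $[c,9/19]$ for general column-stochastic $H$.

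## References

- [ABG] M. Abdolali, G. Barbarino, N. Gillis. Dual simplex volume maximization for simplex-structured matrix factorization. *SIAM J. Imaging Sci.* 17, 2024.
- [AGKM] S. Arora, R. Ge, R. Kannan, A. Moitra. Computing a nonnegative matrix factorization – provably. STOC 2012.
- [AGR] J. Anderson, N. Goyal, L. Rademacher. Efficient learning of simplices. COLT 2013.
- [AK] B. Awerbuch, R. Kleinberg. Online linear optimization and adaptive routing. *J. Comput. Syst. Sci.* 74, 2008.
- [AS] S. Arora, M. Sudan. Improved low-degree testing and its applications. *Combinatorica* 23, 2003.
- [BGKKLS] A. Brieden, P. Gritzmann, R. Kannan, V. Klee, L. Lovász, M. Simonovits. Approximation of diameters: randomization doesn't help. FOCS 1998.
- [BGS] G. Barbarino, N. Gillis, S. Saha. Robustness of minimum-volume nonnegative matrix factorization under an expanded sufficiently scattered condition. arXiv:2511.04291.
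- [FHS] X. Fu, K. Huang, N. Sidiropoulos. On identifiability of nonnegative matrix factorization. *IEEE Signal Process. Lett.* 25, 2018.
- [FHSM] X. Fu, K. Huang, N. Sidiropoulos, W.-K. Ma. Nonnegative matrix factorization for signal and data analytics. *IEEE Signal Process. Mag.* 36, 2019.
- [FMHS] X. Fu, W.-K. Ma, K. Huang, N. Sidiropoulos. Blind separation of quasi-stationary sources: exploiting convex geometry in covariance domain. *IEEE Trans. Signal Process.* 63, 2015.
- [Gi] N. Gillis. *Nonnegative Matrix Factorization.* SIAM, 2020.
- [GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization.* Springer, 1988.
- [GZ] R. Ge, J. Zou. Intersecting faces: non-negative matrix factorization with new guarantees. ICML 2015.
- [HKSS] P. Harsha, M. Kumar, R. Saptharishi, M. Sudan. An improved line-point low-degree test. FOCS 2024; arXiv:2311.12752.
- [HSS] K. Huang, N. Sidiropoulos, A. Swami. Non-negative matrix factorization revisited. *IEEE Trans. Signal Process.* 62, 2014.
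- [HW] D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.* 2, 1987.
- [Kh] L. Khachiyan. Rounding of polytopes in the real number model of computation. *Math. Oper. Res.* 21, 1996.
- [LMLCA] C.-H. Lin, W.-K. Ma, W.-C. Li, C.-Y. Chi, A. Ambikapathi. Identifiability of the simplex volume minimization criterion for blind hyperspectral unmixing: the no-pure-pixel case. *IEEE Trans. Geosci. Remote Sens.* 53, 2015.
- [LWMCW] C.-H. Lin, R. Wu, W.-K. Ma, C.-Y. Chi, Y. Wang. Maximum volume inscribed ellipsoid: a new simplex-structured matrix factorization framework via facet enumeration and convex optimization. *SIAM J. Imaging Sci.* 11, 2018.
- [MMV] K. Makarychev, Y. Makarychev, A. Vijayaraghavan. Bilu–Linial stable instances of max cut and minimum multiway cut. SODA 2014.
- [NRT] A. Nemirovski, C. Roos, T. Terlaky. On maximization of quadratic form over intersection of ellipsoids with common center. *Math. Program.* 86, 1999.
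- [SWW] D. Spielman, H. Wang, J. Wright. Exact recovery of sparsely-used dictionaries. COLT 2012.
- [Va] S. Vavasis. On the complexity of nonnegative matrix factorization. *SIAM J. Optim.* 20, 2009.
- [VV] L. Valiant, V. Vazirani. NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47, 1986.
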